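\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcor}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbb Z}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Hz}{\mathbb H}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\cs}{\mathrm C^*}
\newcommand{\csr}{\mathrm C^*_r}
\newcommand{\CAT}{\mathrm{CAT}}
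\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\asdim}{asdim}

\begin{document}

\title[Baum--Connes for Artin--Tits groups]{The Baum--Connes conjecture and discretisation for Artin--Tits groups of large type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum--Connes conjecture with coefficients for all Artin--Tits groups of large type and for all two-dimensional Artin--Tits groups of hyperbolic type. For large type we show that the pure Artin--Tits group is built from free-by-cyclic groups by amalgamation along free groups. This also gives the strong form of the conjecture and finite asymptotic dimension. For hyperbolic type we construct a hyperbolic quotient whose kernel is an iterated extension of groups with the Haagerup property. It follows that the conjecture with coefficients holds for every Artin--Tits group on three generators. For all these groups we obtain the discretisation formula with arbitrary coefficients, and we compute the K-theory of the associated semigroup $\cs$-algebras.
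\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many K-theory computations for crossed products, semigroup $\cs$-algebras and $\cs$-algebras of ample groupoids assume the Baum--Connes conjecture with coefficients. A basic instance is the \emph{discretisation formula} of Cuntz, Echterhoff and Li \cite{CEL}. If a countable group $\Gamma$ satisfies the conjecture with coefficients and acts on a countable semilattice $E$, then
\begin{equation}\label{e:disc}
\K_*(\Gamma\ltimes_r(A\otimes C_0(E^\times)))\cong \K_*(\Gamma\ltimes_r(A\otimes C_0(\widehat E)))
\end{equation}
for every separable $\Gamma$-$\cs$-algebra $A$. Here $E^\times=E\setminus\{0\}$ is discrete and $\widehat E$ is the space of characters. The formula was extended to partial actions in \cite{Li22} and to inverse semigroup actions by Li and Miller \cite{LM}. The conjecture with coefficients fails for some groups \cite{HLS}, and a counterexample without coefficients has been announced \cite{OAI}. So the hypothesis has to be verified for each class of groups of interest. The goal of this paper is to do so for two of the standard classes of Artin--Tits groups.

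Let $S$ be a finite set with \emph{labels} $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for distinct $s,t\in S$. The \emph{Artin--Tits group} is
\[
\Gamma=\langle\, S \mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ whenever } m_{st}<\infty\,\rangle .
\]
Adding the relations $s^2=1$ gives the Coxeter group $W$, and the kernel $P$ of $\Gamma\to W$ is the \emph{pure} Artin--Tits group. The group $\Gamma$ is \emph{spherical} if $W$ is finite, and of \emph{large type} if all labels are at least $3$.

\begin{introtheorem}[Large type, see Theorem~\ref{t:large}]\label{t:A}
Every Artin--Tits group of large type satisfies the strong Baum--Connes conjecture. In particular, it satisfies the Baum--Connes conjecture with coefficients and is K-amenable.
\end{introtheorem}

Our second theorem allows commuting generators. The group $\Gamma$ is \emph{two-dimensional} if $1/m_{st}+1/m_{tu}+1/m_{su}\le1$ for all distinct $s,t,u\in S$, and of \emph{hyperbolic type} if $W$ is hyperbolic.

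\begin{introtheorem}[Hyperbolic type, see Theorem~\ref{t:hyp}]\label{t:B}
Suppose that
\begin{equation}\label{e:hyp}
\frac1{m_{st}}+\frac1{m_{tu}}+\frac1{m_{su}}<1
\end{equation}
for all distinct $s,t,u\in S$ whose three labels are finite. Then $\Gamma$ satisfies the Baum--Connes conjecture with coefficients. In particular, this holds for every two-dimensional Artin--Tits group of hyperbolic type.
\end{introtheorem}

To our knowledge, both theorems are new even without coefficients. Using the rapid decay property, the conjecture without coefficients was proved by Ciobanu, Holt and Rees \cite{CHR} for certain groups of large type, including those on three generators with labels at least $4$, and by Haettel \cite{Hae} when all labels are at least $5$. That method does not give the coefficients needed for \eqref{e:disc}. With coefficients, the conjecture is known for braid groups \cite{OO2,Sch} and, more generally, for Artin--Tits groups that are virtually poly-free or split as graphs of free groups. Such structures have been found for most spherical types \cite{Bri}, for certain families with even labels \cite{BMP,Bla}, and under restrictions on the defining graph \cite{Squ,Jan}. Theorem~\ref{t:A} needs no condition on the defining graph or on parity.

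The two theorems combine with the known cases as follows. Write $\Gamma_T$ for the subgroup generated by $T\subseteq S$.

\begin{introcor}[see Corollary~\ref{c:general}]\label{c:C}
Suppose that, whenever all labels within $T\subseteq S$ are finite, every irreducible factor of $\Gamma_T$ is of large type, or satisfies \eqref{e:hyp}, or has at most three generators, or is spherical of a type other than $E_6,E_7,E_8,H_4$. Then $\Gamma$ satisfies the Baum--Connes conjecture with coefficients.
\end{introcor}

\begin{introcor}[see Corollary~\ref{c:K}]\label{c:D}
Let $\Gamma$ be as in Corollary~\ref{c:C}. Then \eqref{e:disc} holds for every subgroup of $\Gamma$, and the reduced $\cs$-algebra of the Artin--Tits monoid has the K-theory of $\Cz$. If $\Gamma$ is also two-dimensional, then
\[
\K_0(\csr(\Gamma))\cong\Zz^{1+e+c-|S|},\qquad \K_1(\csr(\Gamma))\cong\Zz^{c}.
\]
Here $e$ is the number of pairs $\{s,t\}$ with finite label, and $c$ is the number of components of the graph on $S$ whose edges are the pairs with odd label.
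\end{introcor}

The proof of Theorem~\ref{t:A} also has a consequence in coarse geometry. Blufstein, Chepoi, Gui and Osajda \cite{BCGO} recently proved exactness for a class containing the groups of large type. For large type we obtain more.

\begin{introtheorem}[see Theorem~\ref{t:asdim}]\label{t:E}
Every Artin--Tits group of large type has finite asymptotic dimension.
\end{introtheorem}

This work was prompted by the theorem of Li and Miller \cite{LM} that, for spherical Artin--Tits groups, \eqref{e:disc} is equivalent to the conjecture with coefficients. They point out that the conjecture with coefficients is open for spherical groups in general. We do not settle that problem, since our methods do not reach the types $E_6,E_7,E_8$ and $H_4$. Nor do they cover every two-dimensional Artin--Tits group.

Let us describe the ideas behind the proofs. The group $P$ is the fundamental group of a $2$-complex $X$ with vertex set $W$. For Theorem~\ref{t:A} we cut $X$ along the mirrors of $W$. The difficulty is to show that the cuts are $\pi_1$-injective. In large type, the vertices running alongside a mirror form a convex subset of $W$, and the part of $X$ next to the mirror has free-by-cyclic fundamental group. These two facts allow us to prove by induction that \emph{every} finite convex subset of $W$ spans a $\pi_1$-injective subcomplex. The computation behind the convexity statement is known from the theory of small roots of Brink and Howlett \cite{BrH}; see \cite{DDH} for large type.

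For Theorem~\ref{t:B} we map $\Gamma$ onto a hyperbolic group, apply Lafforgue's theorem \cite{Laf} to the quotient, and analyse the kernel. Nishikawa and Petrosyan \cite{NP} use this strategy for relatively hyperbolic groups, where the kernel is a free product \cite{DGO}. Our groups need not be relatively hyperbolic, so we fill in several stages. Quotients of this kind were studied by Goldman \cite{Gol} and by Mangioni and Sisto \cite{MS}, and the idea of treating one colour at a time appears in Dahmani's work on Dehn twists \cite{Dah}. The point we have to establish is that the kernel at every stage but the last is free. This comes from a planarity property of the links in the Deligne complex.

The paper is organised as follows. Section~\ref{s:prelim} collects permanence properties and facts about mirrors. Theorem~\ref{t:A} is proved in Section~\ref{s:large}, and Theorem~\ref{t:B} in Section~\ref{s:hyp}. Section~\ref{s:app} contains the applications. Appendix~\ref{s:morse} proves a free product criterion used in Section~\ref{s:hyp}.

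\section{Permanence properties and pure Artin--Tits groups}\label{s:prelim}

All groups in the statements are countable and discrete. We abbreviate the Baum--Connes conjecture with coefficients to BCC.

\subsection{Permanence properties}

A group $G$ satisfies the \emph{strong Baum--Connes conjecture} if $\Cz$ lies in the localising subcategory of $\KK^G$ generated by algebras induced from finite subgroups. This implies BCC and K-amenability \cite{MN}. We use the following results.
\begin{enumerate}[label=(B\arabic*)]
\item Groups with the Haagerup property satisfy the strong conjecture \cite{HK}. Hyperbolic groups satisfy BCC \cite{Laf}.
\item BCC passes to subgroups \cite{CE}.
\item A group acting on a tree without inversions satisfies BCC if its vertex stabilisers do \cite{Pim,OO1}. In particular, BCC passes to amalgamated products and increasing unions.
\item Let $G\to Q$ be surjective. If $Q$ and the preimages of all finite subgroups of $Q$ satisfy BCC, then so does $G$ \cite{CE,OO2}. In particular, BCC passes to finite direct products.
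\end{enumerate}
Statements (B2)--(B4) also hold for the strong conjecture; see \cite[\S~10]{MN} for subgroups and extensions, and \cite{KS,Tu} for trees.

Free groups, abelian groups, Fuchsian groups and Coxeter groups have the Haagerup property. That property passes to subgroups, direct sums and finite extensions \cite{CCJJV}.

\begin{lemma}\label{l:poly}
Let $G_0$ have a subnormal series $G_0\rhd G_1\rhd\dots\rhd G_\ell=1$ whose factors have the Haagerup property. Then every group $G$ containing $G_0$ as a normal subgroup of finite index satisfies BCC.
\end{lemma}

\begin{proof}
We use induction on $\ell$, the case $\ell=0$ being clear. Put $F=G/G_0$. Then $G$ embeds in the wreath product $G_0\wr F$. The latter maps onto $(G_0/G_1)\wr F$, which has the Haagerup property. The preimage of a finite subgroup is a finite extension of $G_1^F$, and $G_1^F$ has a series of length $\ell-1$. Now apply (B1), (B4) and (B2).
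\end{proof}

\subsection{Mirrors}\label{ss:mirrors}

We refer to \cite{Dav} for the facts about Coxeter groups in this subsection. Let $\Sigma$ be the $2$-complex with vertex set $W$, one edge for each pair $\{w,ws\}$ with $s\in S$, and one $2m_{st}$-gon for each coset of a finite subgroup $W_{st}=\langle s,t\rangle$. We call its $2$-cells \emph{polygons}.

We refer to the reflections of $W$ as \emph{mirrors}. The edge $\{w,ws\}$ is \emph{dual} to the mirror $wsw^{-1}$. Removing the edges dual to a mirror $r$ divides $W$ into two \emph{half-spaces}. A polygon is \emph{cut} by $r$ if it has an edge dual to $r$. It then has exactly two such edges, and they are opposite. An edge path is geodesic if and only if its edges are dual to distinct mirrors.

A non-empty subset of $W$ is \emph{convex} if it contains every geodesic between two of its points. Equivalently, it is an intersection of half-spaces. The convex hull of a finite set is finite, because its points are distinguished by the finitely many mirrors that separate the set.

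Two distinct mirrors \emph{cross} if they generate a finite group. Distinct mirrors cutting a common polygon cross.

We also use the geometric representation of $W$. It has simple roots $\alpha_s$ and an invariant form with $B(\alpha_s,\alpha_s)=1$ and $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. The half-spaces are the sets $\{w\mid w^{-1}\alpha>0\}$, where $\alpha$ is a root. If $B(\alpha,\alpha')\le-1$, then the mirrors of $\alpha$ and $\alpha'$ do not cross.

\begin{lemma}\label{l:colour}
The mirrors can be coloured with finitely many colours $1,\dots,k$ so that mirrors of the same colour do not cross.
\end{lemma}

\begin{proof}
This is well known. By Selberg's lemma, $W$ has a torsion-free normal subgroup $W'$ of finite index. Take the $W'$-conjugacy classes of mirrors as colours. For $w\in W'$, the product of $r$ and $wrw^{-1}$ lies in $W'$, so it is trivial or has infinite order.
\end{proof}

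\begin{example}\label{ex:1}
Let $|S|=3$ and let all labels equal $3$. Then $\Sigma$ is the hexagonal tiling of the plane. The mirrors correspond to three families of parallel lines, which may be taken as the colours.
\end{example}

\subsection{The pure group}

Let $X$ be the covering space of the presentation complex of $\Gamma$ with $\pi_1X=P$. Its vertex set is $W$. Over each edge of $\Sigma$ it has two oppositely oriented edges, which form a circle. Over each polygon it has one $2$-cell per vertex, and this cell identifies the two positively oriented geodesic paths from that vertex to the opposite one. For $C\subseteq W$, let $X(C)$ be the union of the cells all of whose vertices lie in $C$. If $C$ is convex, then $X(C)$ is connected.

For $T\subseteq S$, the subgroup $\Gamma_T$ is the Artin--Tits group on $T$ \cite{vdL}. In particular,
\begin{equation}\label{e:infty}
\Gamma=\Gamma_{S\setminus\{s\}}*_{\Gamma_{S\setminus\{s,t\}}}\Gamma_{S\setminus\{t\}}\qquad\text{if }m_{st}=\infty .
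\end{equation}
A \emph{meridian} of a mirror $r$ is an element $gs^2g^{-1}\in P$ such that $gsg^{-1}$ maps to $r$.

We need the standard description of the dihedral case. Let $m=m_{st}<\infty$. Let $u_1,u_2,\dots$ be the sequence $s,t,s,\dots$, and put
\[
p_i=u_1\cdots u_i,\qquad \Delta=p_m,\qquad x_i=p_{i-1}u_i^2p_{i-1}^{-1}\quad(1\le i\le m).
\]
The pure subgroup $P_{st}$ of $\Gamma_{st}$ is the fundamental group of the complement of $m$ lines through the origin in $\Cz^2$. It has the presentation (see \cite[Chapter~5]{OT})
\begin{equation}\label{e:dihedral}
P_{st}=\langle x_1,\dots,x_m\mid z=x_m\cdots x_1\text{ is central}\rangle=F(x_1,\dots,x_{m-1})\times\langle z\rangle ,
\end{equation}
where $z=\Delta^2$ and $F$ denotes a free group. The $x_i$ are meridians of the $m$ mirrors of $W_{st}$, and meridians of the same mirror are conjugate in $P_{st}$. The group $\Gamma_{st}$ is torsion-free and is a central extension of a virtually free group. It therefore satisfies the strong conjecture, by (B1) and (B4).

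BCC is not known to pass to finite extensions. The next proposition avoids this problem.

\begin{proposition}\label{p:pure}
Let $\Gamma$ be two-dimensional. If $P$ satisfies the strong Baum--Connes conjecture, then so does $\Gamma$.
\end{proposition}

\begin{proof}
Every finite subgroup of $W$ is conjugate into a finite standard parabolic subgroup $W_T$, and $|T|\le2$ as $\Gamma$ is two-dimensional. By (B1), (B2) and (B4), it suffices to treat the preimage $G_T\subseteq\Gamma$ of such a $W_T$.

The nearest point projection $W\to W_T$ extends to a $W_T$-equivariant retraction $X\to X(W_T)$ \cite[Theorem~2.2]{GP}. Passing to the quotients by $W_T$ gives a retraction $G_T\to\Gamma_T$ compatible with the maps to $W_T$. Its kernel therefore lies in $P$. As $\Gamma_T$ is torsion-free and satisfies the strong conjecture, (B2) and (B4) complete the proof.
\end{proof}

\section{Cutting along mirrors}\label{s:large}

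In this section $\Gamma$ is of large type. It is then two-dimensional, so $\Sigma$ is the Davis complex of $W$ and carries a $W$-invariant $\CAT(0)$ metric \cite[Chapter~12]{Dav}. The fixed set $\Sigma^r$ of a mirror $r$ is a graph, with a vertex in each edge dual to $r$ and an edge across each polygon cut by $r$. Being convex in the $\CAT(0)$ metric, it is a tree.

\subsection{The two sides of a mirror}

\begin{definition}
Let $h$ be a half-space of a mirror $r$. The \emph{side} $N(h)$ is the subgraph of $\Sigma$ formed by the endpoints in $h$ of the edges dual to $r$, together with the halves in $h$ of the boundaries of the polygons cut by $r$. The half of a $2m$-gon is a path with $m-1$ edges.
\end{definition}

The following lemma is where we use the full strength of the hypothesis on the labels.

\begin{lemma}\label{l:side}
The graph $N(h)$ is a tree and contains every geodesic edge path between two of its vertices. In particular, the vertex set of each subtree of $N(h)$ is convex.
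\end{lemma}

\begin{proof}
Write $h=\{w\mid w^{-1}\alpha>0\}$. Let $w$ be a vertex of $N(h)$ and put $\beta=w^{-1}\alpha$. There are two cases.
\begin{enumerate}[label=(\roman*)]
\item The vertex $w$ is an endpoint of an edge $\{w,ws\}$ dual to $r$. Then $\beta=\alpha_s$.
\item The vertex $w$ is an inner vertex of the half of a polygon $wW_{st}$. Then $\beta=a\alpha_s+b\alpha_t$ is a positive root of $W_{st}$ which is not simple. Both $a$ and $b$ have the form $\sin(i\pi/m_{st})/\sin(\pi/m_{st})$ with $0<i<m_{st}$, so $a,b\ge1$.
\end{enumerate}
The root $\beta$ determines the case. It also determines the edge in (i) and the polygon in (ii). Hence $N(h)$ is isomorphic to a subdivision of the tree $\Sigma^r$.

Every edge of $N(h)$ is dual to a mirror which crosses $r$. We claim that an edge $\{w,wu\}$ outside $N(h)$, with $w\in N(h)$, is dual to a mirror which does not cross $r$. The root of that mirror is $w\alpha_u$, and $B(\alpha,w\alpha_u)=B(\beta,\alpha_u)$.

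In case (i), the edge belongs to $N(h)$ if $u\ne s$ and $m_{su}<\infty$. So either $u=s$, and the mirror is $r$ itself, or $m_{su}=\infty$, and $B(\beta,\alpha_u)=-1$. In case (ii) we have $u\notin\{s,t\}$, and
\begin{equation}\label{e:root}
B(\beta,\alpha_u)=-a\cos\frac{\pi}{m_{su}}-b\cos\frac{\pi}{m_{tu}}\le-\frac{a+b}2\le-1 .
\end{equation}
This proves the claim.

Thus the mirror of such an edge is dual to no edge of the connected graph $N(h)$, and $N(h)$ lies in one of its half-spaces. A path which leaves $N(h)$ through this edge and returns to $N(h)$ has two edges dual to the same mirror. It is therefore not geodesic.
\end{proof}

\begin{example}
In Example~\ref{ex:1}, the side $N(h)$ is the zigzag line between $r$ and the next parallel mirror. It is the intersection of two half-spaces, and equality holds in \eqref{e:root}.
\end{example}

\begin{definition}
A \emph{band} along $r$ is the vertex set $K$ of the union of those edges and polygons which correspond to the cells of a finite subtree of $\Sigma^r$. If $h^\pm$ are the half-spaces of $r$, we put $K^\pm=K\cap h^\pm$.
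\end{definition}

By Lemma~\ref{l:side}, the sets $K^\pm$ are convex and span trees in $\Sigma$. So the $X(K^\pm)$ are connected graphs. Moreover, $X(K)$ is exactly the union of the circles $X(e)$ and the complexes $X(\Pi)$, where $e$ and $\Pi$ run over the dual edges and polygons of the band.

Define $\lk_r\colon P\to\Zz$ by counting with signs how often a loop traverses edges of $X$ that lie over edges dual to $r$, and dividing by $2$. This is well defined because the two sides of each relation have the same count. It takes the value $1$ on meridians of $r$ and the value $0$ on all other meridians.

\begin{lemma}\label{l:band}
Let $K$ be a band along $r$. Each of the free groups $\pi_1X(K^\pm)$ maps isomorphically onto the kernel of $\lk_r\colon\pi_1X(K)\to\Zz$. In particular, $\pi_1X(K)\cong F\rtimes\Zz$ for a free group $F$ of finite rank.
\end{lemma}

\begin{proof}
Suppose first that $K$ is a single polygon. After a left translation and possibly exchanging $s$ and $t$, the half $K^+$ is the image in $W$ of $\{1,p_1,\dots,p_{m-1}\}$. Then $\pi_1X(K^+)$ has a free basis which maps to $x_1,\dots,x_{m-1}$, while $x_m$ is a meridian of $r$. Since $\lk_r(z)=1$, the claim follows from \eqref{e:dihedral}.

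In general, the complexes $X(\Pi)$ are glued along the circles $X(e)$ in the pattern of a tree. The homomorphism $\lk_r$ is an isomorphism on each $\pi_1X(e)$. Consider the infinite cyclic cover of $X(K)$ defined by $\lk_r$. In it the preimage of each $X(\Pi)$ is connected, and the preimage of each $X(e)$ is a line. By van Kampen's theorem, the kernel of $\lk_r$ is the free product of its kernels on the groups $\pi_1X(\Pi)$.

The graph $X(K^+)$ lifts to this cover. It is obtained by gluing the graphs $X(\Pi\cap h^+)$ at points, in the pattern of the same tree. So the case of one polygon gives the claim for $K^+$. The argument for $K^-$ is the same.
\end{proof}

\subsection{Convex sets}

Let $C\subseteq W$ be finite and convex. Let $r$ be a mirror such that both sets $C^\pm=C\cap h^\pm$ are non-empty. Let $K$ be the vertex set of the union of the edges dual to $r$ and the polygons cut by $r$ which are contained in $C$.

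Then $K$ is a band. Indeed, it is non-empty because $C$ is connected. Suppose that $\{w,rw\}$ and $\{w',rw'\}$ are dual edges in $C$, with $w,w'\in h^+$. By Lemma~\ref{l:side}, the path from $w$ to $w'$ in $N(h^+)$ is geodesic, and so is its image under $r$. Both paths lie in $C$. Hence $C$ contains all polygons along the segment of $\Sigma^r$ between the two edges.

A cell of $X(C)$ with vertices in both half-spaces lies in $X(K)$. Therefore
\begin{equation}\label{e:union}
X(C)=X(C^+)\cup X(K)\cup X(C^-),\qquad X(C^\pm)\cap X(K)=X(K^\pm).
\end{equation}

\begin{theorem}\label{t:convex}
Let $C\subseteq W$ be finite and convex.
\begin{enumerate}[label=(\roman*)]
\item For every mirror $r$ separating $C$, the decomposition \eqref{e:union} gives an amalgamated product with injective edge maps,
\[
\pi_1X(C)\cong\pi_1X(C^+)*_F(F\rtimes\Zz)*_F\pi_1X(C^-),
\]
where $F$ is free of finite rank.
\item For every convex $C'\subseteq C$, the map $\pi_1X(C')\to\pi_1X(C)$ is injective.
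\end{enumerate}
\end{theorem}

\begin{proof}
We prove both statements by induction on $|C|$. They are trivial if $|C|=1$.

(i) The sets $C^\pm$ are convex and smaller than $C$, and they contain the convex sets $K^\pm$. By the induction hypothesis, the maps $\pi_1X(K^\pm)\to\pi_1X(C^\pm)$ are injective. The maps $\pi_1X(K^\pm)\to\pi_1X(K)$ are injective by Lemma~\ref{l:band}. Now apply van Kampen's theorem to \eqref{e:union}.

(ii) Assume $C'\ne C$. As $C'$ is an intersection of half-spaces, there is a mirror separating $C$ with $C'\subseteq C^+$. Then $\pi_1X(C')$ injects into $\pi_1X(C^+)$ by the induction hypothesis, and $\pi_1X(C^+)$ injects into $\pi_1X(C)$ by (i).
\end{proof}

\begin{theorem}\label{t:large}
Every Artin--Tits group of large type satisfies the strong Baum--Connes conjecture.
\end{theorem}

\begin{proof}
The groups $F\rtimes\Zz$ satisfy it by (B1) and (B4). By Theorem~\ref{t:convex}(i), (B3) and induction on $|C|$, so does $\pi_1X(C)$ for every finite convex set $C$. Write $W$ as an increasing union of finite convex sets $C_i$. By Theorem~\ref{t:convex}(ii), $P$ is the increasing union of the groups $\pi_1X(C_i)$. So $P$ satisfies the strong conjecture by (B3), and Proposition~\ref{p:pure} applies.
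\end{proof}

\begin{remark}
Inequality \eqref{e:root} can fail when a label equals $2$. If $m_{st}=3$, $m_{su}=2$ and $m_{tu}=7$, then $B(\alpha_s+\alpha_t,\alpha_u)=-\cos(\pi/7)>-1$. This is why the next section uses a different method.
\end{remark}

\section{Filling along mirrors}\label{s:hyp}

The aim of this section is the following theorem.

\begin{theorem}\label{t:hyp}
If \eqref{e:hyp} holds for all triples with finite labels, then $\Gamma$ satisfies BCC.
\end{theorem}

By \eqref{e:infty}, (B3) and induction on $|S|$, we may assume that all labels are finite. We may also assume that $|S|\ge3$. Fix an integer $n\ge4$ larger than all labels. We shall kill the $n$-th powers of the meridians one colour at a time, and then make the dihedral subgroups finite.

\subsection{Dihedral fillings}

Fix distinct $s,t\in S$ and put $m=m_{st}$. Let $\Lambda$ be the graph with vertex set $\Gamma_{st}/\langle s\rangle\sqcup\Gamma_{st}/\langle t\rangle$ in which each $g\in\Gamma_{st}$ is an edge of length $1$ from $g\langle s\rangle$ to $g\langle t\rangle$. Appel and Schupp \cite[Lemma~6]{AS} showed that $\Lambda$ has girth $2m$. The group $P_{st}$ acts freely on the edges. The stabiliser of a vertex is generated by a meridian, and we call the mirror of that meridian the \emph{type} of the vertex.

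For a set $J$ of mirrors of $W_{st}$, let $N^J\lhd P_{st}$ be generated by the $n$-th powers of the meridians of the mirrors in $J$. Put
\[
P^J=P_{st}/N^J,\qquad\Lambda^J=N^J\backslash\Lambda .
\]
When $J$ consists of all mirrors, the girth estimate below is due to Goldman \cite{Gol}.

\begin{lemma}\label{l:local}
$ $
\begin{enumerate}[label=(\roman*)]
\item In $P^J$, meridians of mirrors in $J$ have order $n$, and all other meridians have infinite order.
\item The graph $\Lambda^J$ has girth at least $2m$.
\item Let $J'=J\sqcup\{r\}$. The group $R=N^{J'}/N^J$, which acts on $\Lambda^J$ with quotient $\Lambda^{J'}$, is free. If $U\subseteq\Lambda^{J'}$ is an open ball of radius $m/2$, then the fundamental group of the quotient graph of groups over $U$ maps isomorphically onto a free factor of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m=2$, then $P_{st}=\Zz^2$ and $\Lambda^J$ is a complete bipartite graph. The group $R\cong\Zz$ fixes the vertices of type $r$ and acts freely on the others. The ball $U$ contains at most one vertex of each type. This gives all three claims. From now on let $m\ge3$.

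\emph{A planar quotient.} Right multiplication by $\Delta$ defines a free action of $\Zz$ on $\Lambda$, which commutes with the left action. Put $\Theta=\Lambda/\langle\Delta\rangle$. For $g\in\Gamma_{st}$, the edges $g,gs,gst,\dots$ close up to a cycle of length $m$ in $\Theta$, and so do the edges $g,gt,gts,\dots$. Attach an $m$-gon to each such cycle. Then every edge lies in two $m$-gons, and the link of every vertex is a line.

The group $P_{st}/\langle z\rangle$ acts freely on the complement of the vertices. The quotient is a sphere made of two $m$-gons, with the $m$ vertices removed. Its fundamental group maps onto $P_{st}/\langle z\rangle$. Both groups are free of rank $m-1$, so this map is an isomorphism. Thus the complement of the vertices is the universal cover of the punctured sphere, and meridians correspond to loops around the punctures.

It follows that $G^J=P^J/\langle z\rangle$ is the orbifold fundamental group of the sphere with cone points of order $n$ at $J$ and cusps at the remaining punctures. This orbifold is hyperbolic because $n\ge4$. The graph $\Theta^J=N^J\backslash\Theta$ is the $1$-skeleton, including ideal vertices, of a reflection tiling of $\Hz^2$ by $m$-gons with angles $\pi/n$ and $0$. Reading off the orders of the meridians in $G^J$ proves (i).

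Next we check that $z$ has infinite order in $P^J$. It is enough to do this when $J$ consists of all mirrors. The images of the $x_i$ in $G^J$ are then rotations through $2\pi/n$ in the same sense. They lift to elements $\tilde x_i$ of the universal cover $L$ of $\mathrm{PSL}_2(\Rz)$ such that $\tilde x_i^n=\zeta$, a fixed generator of the centre. We have $\tilde x_m\cdots\tilde x_1=\zeta^d$ for some $d\in\Zz$. So $x_i\mapsto(\tilde x_i,-1/n)$ defines a homomorphism from $P^J$ to $(L\times\Rz)/\langle(\zeta,-1)\rangle$. It sends $z$ to the class of $(1,d-m/n)$, which has infinite order as $0<m/n<1$.

Consequently $\langle\Delta\rangle$ still acts freely on $\Lambda^J$. Hence $\Lambda^J\to\Theta^J$ is an infinite cyclic covering, and $\Lambda\to\Theta$ is its pullback along $\Theta\to\Theta^J$.

\emph{Proof of (ii).} From a vertex of $\Theta^J$ in $\Hz^2$ there issue $2n$ geodesic rays contained in $\Theta^J$. A simple cycle enclosing the vertex meets these rays in $2n$ distinct vertices. So a simple cycle of length less than $2m$ encloses no vertex. It bounds a polygon which is divided into tiles by non-crossing diagonals. In particular, $\Theta^J$ has girth at least $m$.

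Such a polygon lifts, tile by tile, to the tiling of $\Theta$. Now take a connected subgraph of $\Theta^J$ with fewer than $2m$ edges. Each of its $2$-connected blocks lies in the polygon bounded by its outer cycle, and so lifts to $\Theta$. The blocks and the remaining edges are joined in the pattern of a tree. Hence the whole subgraph lifts.

Suppose that $\Lambda^J$ has a simple cycle of length less than $2m$. Lift its image in $\Theta^J$ to $\Theta$. As $\Lambda$ is the pullback, the cycle itself lifts to a cycle in $\Lambda$. This contradicts the theorem of Appel and Schupp.

\emph{Proof of (iii).} Since $z$ has infinite order in $P^{J'}$, the group $R$ maps isomorphically onto the kernel of $G^J\to G^{J'}$. This kernel is $\pi_1(\Hz^2\setminus V)$, where $V$ is the set of vertices of type $r$ in $\Theta^{J'}$. So $R$ is free.

As $\Theta^{J'}$ has girth at least $m$, the covering $\Lambda^{J'}\to\Theta^{J'}$ embeds $U$ as a tree, and it identifies the two graphs of groups over $U$. Shorten the open ends of this tree slightly. Then thicken it, using thin strips around edges, small discs around vertices in $\Hz^2$, and small horodiscs around ideal vertices. The result is a simply connected subsurface $Z$, closed in $\Hz^2$, such that $Z\cap V$ is the set of vertices of type $r$ in $U$.

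The homomorphism in (iii) is $\pi_1(Z\setminus V)\to\pi_1(\Hz^2\setminus V)$. If $Z$ is not compact, its boundary components are lines, and van Kampen's theorem shows that this is the inclusion of a free factor. If $Z$ is compact, join it to infinity by a thin strip avoiding $V$ and argue in the same way.
\end{proof}

Now let $J$ consist of all mirrors. Then $N^J$ is normal in $\Gamma_{st}$, and $\Gamma_{st}/N^J$ acts properly and cocompactly on the locally finite graph $\Lambda^J$. This group is finite if $m=2$. If $m\ge3$, it is virtually the fundamental group of a circle bundle over a closed surface. In both cases it is residually finite. So we can choose a normal subgroup of finite index
\begin{equation}\label{e:Rst}
R_{st}\lhd\Gamma_{st}/N^J,\qquad R_{st}\subseteq P^J,
\end{equation}
which acts freely on $\Lambda^J$ with a quotient of girth at least $2m$. The group $R_{st}$ is finite or a central extension of a Fuchsian group.

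\subsection{Global fillings}

Let $D$ be the Deligne complex of $\Gamma$ \cite{CD}. It is the geometric realisation of the poset of cosets $g\Gamma_T$ with $|T|\le2$. It is simply connected because $\Gamma$ is the colimit of these subgroups. Every triangle has the form $(g,\ g\langle s\rangle,\ g\Gamma_{st})$.

We use Moussong's piecewise hyperbolic metric. Give this triangle the angle $\pi/2$ at $g\langle s\rangle$, the angle $\pi/(2m_{st})$ at $g\Gamma_{st}$, and a side of length $\varepsilon$ from $g$ to $g\langle s\rangle$. As $\varepsilon\to0$, the third angle tends to $\pi/2-\pi/(2m_{st})$. There are three kinds of vertex link.
\begin{itemize}
\item The link of $g$ is a subdivision of the complete graph on $S$, with edge lengths close to $\pi-\pi/m_{st}$. For the limiting lengths, all triangles are longer than $2\pi$ by \eqref{e:hyp}. So are all longer cycles, as \eqref{e:hyp} forbids two adjacent labels $2$. We fix $\varepsilon$ so small that this remains true.
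\item The link of $g\langle s\rangle$ is a complete bipartite graph with edges of length $\pi/2$. Its two parts correspond to the elements of $g\langle s\rangle$ and to the cosets $g\Gamma_{st}$ with $t\ne s$.
\item The link of $g\Gamma_{st}$ is a subdivision of $\Lambda$, rescaled by $\pi/m_{st}$.
\end{itemize}

Colour the mirrors as in Lemma~\ref{l:colour}. For $0\le j\le k$, let $N_j\lhd P$ be generated by the $n$-th powers of the meridians of the mirrors of colour at most $j$. Then $N_0=1$, and $N_k$ is normal in $\Gamma$. Let $N_{k+1}\subseteq P$ be the normal closure in $\Gamma$ of the preimages in $\Gamma_{st}$ of the groups $R_{st}$. Put $Y_j=N_j\backslash D$.

\begin{lemma}\label{l:cat}
Each $Y_j$ is $\CAT(-1)$. The intersection of $N_j$ with the stabiliser of a vertex of $D$ is the prescribed local subgroup, namely:
\begin{itemize}
\item at $g\langle s\rangle$, the group $\langle gs^{2n}g^{-1}\rangle$ if the corresponding mirror has colour at most $j$, and the trivial group otherwise;
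\item at $g\Gamma_{st}$, for $j\le k$, the conjugate by $g$ of $N^J$, where $J$ corresponds to the mirrors of colour at most $j$;
\item at $g\Gamma_{st}$, for $j=k+1$, the conjugate by $g$ of the preimage of $R_{st}$.
\end{itemize}
\end{lemma}

\begin{proof}
The action of $P$ on $D$ defines a complex of groups over $P\backslash D$ with fundamental group $P$. Divide each local group by the prescribed subgroup. The structure maps remain injective, by Lemma~\ref{l:local}(i) and because $R_{st}$ acts freely on $\Lambda^J$. We obtain a complex of groups with fundamental group $P/N_j$.

In its local developments, links of the first kind are unchanged, and links of the second kind are still complete bipartite graphs. Links of the third kind have no cycles shorter than $2\pi$, by Lemma~\ref{l:local}(ii) and the choice of $R_{st}$. So the complex of groups has curvature at most $-1$. By \cite[Theorem~III.$\mathcal C$.4.17]{BH} it is developable, and its simply connected development is $\CAT(-1)$. Developability says that the local groups inject into $P/N_j$. This is the assertion about stabilisers, and it identifies the development with $Y_j$.
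\end{proof}

\begin{proposition}\label{p:kernels}
For $1\le j\le k$, the group $N_j/N_{j-1}$ is free. The group $N_{k+1}/N_k$ is a free product of subgroups of copies of the groups $R_{st}$.
\end{proposition}

\begin{proof}
The group $N_j/N_{j-1}$ acts on $Y_{j-1}$ with quotient $Y_j$, and it acts freely on the triangles. Its stabilisers are given by Lemma~\ref{l:cat}. We verify the hypothesis of Lemma~\ref{l:morse} at each vertex.

Let $j\le k$. The stabiliser of a vertex $g$ is trivial. The stabiliser of a vertex $g\langle s\rangle$ is trivial or infinite cyclic. In the second case it fixes one part of the bipartite link and acts freely on the other. An open ball of radius $\pi/2$ in the quotient link contains at most one vertex from each part. Its fundamental group is therefore trivial or the whole stabiliser.

The mirrors at a vertex $g\Gamma_{st}$ cross pairwise, so at most one of them has colour $j$. If there is none, the stabiliser is trivial. If there is one, the stabiliser is free and the hypothesis is Lemma~\ref{l:local}(iii), since the angle $\pi/2$ corresponds to the length $m_{st}/2$. All stabilisers are free, so Lemma~\ref{l:morse} shows that $N_j/N_{j-1}$ is free.

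For $j=k+1$, the only non-trivial stabilisers are the copies of $R_{st}$, and they act freely on the links. The fundamental groups of the balls are trivial, so Lemma~\ref{l:morse} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hyp}]
The group $Q=\Gamma/N_{k+1}$ acts on the $\CAT(-1)$ complex $Y_{k+1}$ with finite stabilisers and finitely many orbits of cells. Hence $Q$ is hyperbolic, and it satisfies BCC by (B1).

The free product $N_{k+1}/N_k$ maps onto the direct sum of its factors, and the kernel is free by the Kurosh subgroup theorem. The direct sum is a central extension of a direct sum of Fuchsian and finite groups. Together with Proposition~\ref{p:kernels}, this shows that $N_{k+1}$ has a finite subnormal series whose factors have the Haagerup property. By Lemma~\ref{l:poly}, the preimage in $\Gamma$ of every finite subgroup of $Q$ satisfies BCC. Now apply (B4).
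\end{proof}

\section{Applications and examples}\label{s:app}

\subsection{Further Artin--Tits groups}

\begin{corollary}\label{c:general}
Suppose that, whenever all labels within $T\subseteq S$ are finite, each irreducible factor of $\Gamma_T$ has one of the following properties:
\begin{enumerate}[label=(\roman*)]
\item it is of large type;
\item all its triples satisfy \eqref{e:hyp};
\item it is spherical of a type other than $E_6,E_7,E_8,H_4$;
\item it has at most three generators.
\end{enumerate}
Then $\Gamma$ satisfies BCC. In particular, every Artin--Tits group on at most three generators satisfies BCC.
\end{corollary}

\begin{proof}
By \eqref{e:infty}, (B3) and (B4), it suffices to treat the factors. Cases (i) and (ii) are Theorems~\ref{t:large} and~\ref{t:hyp}.

In case (iii), the pure groups of types $A_n$, $B_n$, $D_n$, $F_4$ and $I_2(m)$ have finite subnormal series with free factors \cite{Bri}, so Lemma~\ref{l:poly} applies. The group of type $H_3$ embeds in the group of type $D_6$ \cite{Cri}.

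In case (iv), the only groups not yet covered have labels $(2,4,4)$ or $(2,3,6)$. These are fundamental groups of graphs of free groups \cite{Squ}, so (B1) and (B3) apply.
\end{proof}

\subsection{Discretisation and K-theory}

Let $M_\Gamma$ be the monoid with the same presentation as $\Gamma$, and let $\cs_\lambda(M_\Gamma)$ be the $\cs$-algebra generated by its left regular representation. The numbers $e$ and $c$ are defined in Corollary~\ref{c:D}.

\begin{corollary}\label{c:K}
Let $\Gamma$ be as in Corollary~\ref{c:general}.
\begin{enumerate}[label=(\roman*)]
\item The discretisation formula \eqref{e:disc} holds, with arbitrary coefficients, for every subgroup of $\Gamma$.
\item We have $\K_0(\cs_\lambda(M_\Gamma))=\Zz[1]\cong\Zz$ and $\K_1(\cs_\lambda(M_\Gamma))=0$.
\item If $\Gamma$ is two-dimensional, then $\K_0(\csr(\Gamma))\cong\Zz^{1+e+c-|S|}$ and $\K_1(\csr(\Gamma))\cong\Zz^c$, and the only idempotents in $\csr(\Gamma)$ are $0$ and $1$.
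\end{enumerate}
\end{corollary}

\begin{proof}
(i) This follows from (B2) and \cite[Theorem~3.12]{CEL}.

(ii) By \cite{Li22}, if a right LCM monoid embeds in a group satisfying BCC, then the inclusion of the reduced $\cs$-algebra of its group of units induces an isomorphism in K-theory. The monoid $M_\Gamma$ is right LCM, has no non-trivial units, and embeds in $\Gamma$ \cite{Par}.

(iii) The presentation complex of $\Gamma$ is aspherical \cite{CD,CD2}. So $\Gamma$ is torsion-free, and the Baum--Connes conjecture identifies $\K_*(\csr(\Gamma))$ with the K-homology of this finite $2$-complex. That is $\Zz\oplus H_2(\Gamma)$ in degree $0$ and $H_1(\Gamma)\cong\Zz^c$ in degree $1$. The group $H_2(\Gamma)$ is free abelian, and the Euler characteristic $1-|S|+e$ shows that its rank is $e+c-|S|$. The statement about idempotents is the standard consequence of surjectivity of the assembly map for torsion-free groups.
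\end{proof}

\begin{example}
Let $\Gamma$ have $d\ge2$ generators, any two of which satisfy $sts=tst$. Then $e=d(d-1)/2$ and $c=1$, so
\[
\K_0(\csr(\Gamma))\cong\Zz^{2+d(d-3)/2},\qquad\K_1(\csr(\Gamma))\cong\Zz .
\]
As $\Gamma$ is K-amenable by Theorem~\ref{t:large}, the full group $\cs$-algebra has the same K-theory.
\end{example}

\subsection{Asymptotic dimension}

\begin{theorem}\label{t:asdim}
Let $\Gamma$ be of large type, and let $k$ be the number of colours in Lemma~\ref{l:colour}. Then $\asdim P\le k+2$, and $\Gamma$ has finite asymptotic dimension.
\end{theorem}

\begin{proof}
We use three results. The fundamental group of a finite graph of finitely generated groups, with vertex groups of asymptotic dimension at most $d$, has asymptotic dimension at most $d+1$ \cite{BD}. Asymptotic dimension is subadditive in extensions, and equals the supremum over finitely generated subgroups \cite{DS}. Coxeter groups have finite asymptotic dimension \cite{DJ}.

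Let $C$ be a finite convex set which is separated only by mirrors of colour at most $j$. We claim that $\asdim\pi_1X(C)\le j+2$. If $j=0$, then $C$ is a point. Otherwise, cut $C$ along all mirrors of colour $j$ which separate it. No polygon is cut by two of them. So $X(C)$ is obtained from the complexes $X(C_i)$ of the resulting convex pieces by attaching one complex $X(K)$ for each mirror, along $X(K^+)$ and $X(K^-)$.

By Lemma~\ref{l:band} and Theorem~\ref{t:convex}(ii), this is a finite graph of groups. Its vertex groups $F\rtimes\Zz$ have asymptotic dimension at most $2$. Its vertex groups $\pi_1X(C_i)$ have asymptotic dimension at most $j+1$, by induction. The claim follows.

Every finitely generated subgroup of $P$ lies in some $\pi_1X(C)$. Hence $\asdim P\le k+2$, and $\asdim\Gamma\le k+2+\asdim W<\infty$.
\end{proof}

\appendix

\section{A free product criterion}\label{s:morse}

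The following lemma is proved by Morse theory for the distance function on the quotient.

\begin{lemma}\label{l:morse}
Let a group $R$ act without inversions on a simply connected $2$-complex $Y'$ which is a union of triangles, and assume that it acts freely on the set of triangles. Suppose that $Y=R\backslash Y'$ is a piecewise hyperbolic $\CAT(-1)$ complex with finitely many isometry types of cells. Suppose also that, for every vertex $v$ of $Y$ and every open ball $U$ of radius $\pi/2$ in its link, the fundamental group of the quotient graph of groups over $U$ maps isomorphically onto a free factor of the vertex group $R_v$. Then $R$ is a free product of edge groups and free factors of vertex groups.
\end{lemma}

\begin{proof}
Consider the map $q\colon ER\times_RY'\to Y$, whose domain has fundamental group $R$. The preimage of the open star of a cell $\tau$ has fundamental group $R_\tau$.

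Fix a point $o$ inside a triangle of $Y$. Every closed cell has a unique point closest to $o$. Call these points \emph{critical}. A geodesic of bounded length passes through a bounded number of cells \cite[Chapter~I.7]{BH}, and there are finitely many isometry types of cells. Hence the distances from $o$ to the critical points form a discrete set $0=d_0<d_1<\cdots$.

Let $O_i$ be the union of the open cells whose closures are within distance $d_i$ of $o$. These sets are open and exhaust $Y$. The set $O_0$ is an open triangle, so $q^{-1}(O_0)$ is simply connected.

For $i\ge1$, we obtain $O_i$ from $O_{i-1}$ by adding, for each critical point $p$ at distance $d_i$, the open star of the open cell $\tau$ containing $p$. By strict convexity of the distance function, two such stars meet only inside $O_{i-1}$. Let $L_p$ be the intersection of the star with $O_{i-1}$. By convexity and the first variation formula, $L_p$ consists of the open cells whose closures contain a direction at $p$ making an angle less than $\pi/2$ with the direction to $o$. Van Kampen's theorem shows that adding the star replaces the current fundamental group $G$ by the pushout
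\[
G*_{\pi_1q^{-1}(L_p)}R_\tau ,
\]
provided that $L_p$ is connected.

The cell $\tau$ is not a triangle, as $p\ne o$ is its closest point. If $\tau$ is an edge, the geodesic from $p$ to $o$ is orthogonal to it. Then $L_p$ is the single open triangle which this geodesic enters, and the new group is $G*R_\tau$.

If $\tau$ is a vertex $v$, let $U$ be the open ball of radius $\pi/2$ about the direction to $o$. Then $L_p$ is the open cone, without its apex, on the union of the open cells of the link which meet $U$. The link has no cycles shorter than $2\pi$, and its edges are shorter than $\pi$. So this union is a tree with the same vertices as $U$. By hypothesis, $R_v=\pi_1q^{-1}(L_p)*R'_v$ for some subgroup $R'_v$, and the new group is $G*R'_v$.

Taking the union over all $i$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} K.~I. Appel and P.~E. Schupp, \emph{Artin groups and infinite Coxeter groups}, Invent. Math. 72 (1983).

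\bibitem{BD} G. Bell and A. Dranishnikov, \emph{On asymptotic dimension of groups acting on trees}, Geom. Dedicata 103 (2004).

\bibitem{Bla} R. Blasco-Garc\'ia, \emph{Poly-freeness in large even Artin groups}, J. Group Theory 25 (2022).

\bibitem{BMP} R. Blasco-Garc\'ia, C. Mart\'inez-P\'erez and L. Paris, \emph{Poly-freeness of even Artin groups of FC type}, Groups Geom. Dyn. 13 (2019).

\bibitem{BCGO} M. Blufstein, V. Chepoi, H. Gui and D. Osajda, \emph{Fit systolic groups, exactly}, arXiv:2602.16472.

\bibitem{BH} M.~R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Bri} E. Brieskorn, \emph{Sur les groupes de tresses}, S\'eminaire Bourbaki, Exp. 401, Lecture Notes in Math. 317, Springer, 1973.

\bibitem{BrH} B. Brink and R.~B. Howlett, \emph{A finiteness property and an automatic structure for Coxeter groups}, Math. Ann. 296 (1993).

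\bibitem{CE} J. Chabert and S. Echterhoff, \emph{Permanence properties of the Baum--Connes conjecture}, Doc. Math. 6 (2001).

\bibitem{CD} R. Charney and M.~W. Davis, \emph{The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups}, J. Amer. Math. Soc. 8 (1995).

\bibitem{CD2} R. Charney and M.~W. Davis, \emph{Finite $K(\pi,1)$s for Artin groups}, in: Prospects in topology, Ann. of Math. Stud. 138, 1995.

\bibitem{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, \emph{Groups with the Haagerup property}, Birkh\"auser, 2001.

\bibitem{CHR} L. Ciobanu, D.~F. Holt and S. Rees, \emph{Rapid decay and Baum--Connes for large type Artin groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{Cri} J. Crisp, \emph{Injective maps between Artin groups}, in: Geometric group theory down under, de Gruyter, 1999.

\bibitem{CEL} J. Cuntz, S. Echterhoff and X. Li, \emph{On the K-theory of crossed products by automorphic semigroup actions}, Q. J. Math. 64 (2013).

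\bibitem{Dah} F. Dahmani, \emph{The normal closure of big Dehn twists and plate spinning with rotating families}, Geom. Topol. 22 (2018).

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{Dav} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DDH} P. Dehornoy, M. Dyer and C. Hohlweg, \emph{Garside families in Artin--Tits monoids and low elements in Coxeter groups}, C. R. Math. Acad. Sci. Paris 353 (2015).

\bibitem{DJ} A. Dranishnikov and T. Januszkiewicz, \emph{Every Coxeter group acts amenably on a compact space}, Topology Proc. 24 (1999).

\bibitem{DS} A. Dranishnikov and J. Smith, \emph{Asymptotic dimension of discrete groups}, Fund. Math. 189 (2006).

\bibitem{GP} E. Godelle and L. Paris, \emph{$K(\pi,1)$ and word problems for infinite type Artin--Tits groups, and applications to virtual braid groups}, Math. Z. 272 (2012).

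\bibitem{Gol} K. Goldman, \emph{2-dimensional Shephard groups}, preprint, 2024.

\bibitem{Hae} T. Haettel, \emph{XXL type Artin groups are CAT(0) and acylindrically hyperbolic}, Ann. Inst. Fourier 72 (2022).

\bibitem{HK} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002).

\bibitem{Jan} K. Jankiewicz, \emph{Residual finiteness of certain 2-dimensional Artin groups}, Adv. Math. 405 (2022).

\bibitem{KS} G. Kasparov and G. Skandalis, \emph{Groups acting on buildings, operator K-theory, and Novikov's conjecture}, K-Theory 4 (1991).

\bibitem{Laf} V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012).

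\bibitem{vdL} H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, PhD thesis, Nijmegen, 1983.

\bibitem{Li22} X. Li, \emph{K-theory for semigroup $\cs$-algebras and partial crossed products}, Comm. Math. Phys. 390 (2022).

\bibitem{LM} X. Li and A. Miller, \emph{Discretisation and independent resolutions of ample groupoids}, arXiv:2606.21761.

\bibitem{MS} G. Mangioni and A. Sisto, \emph{Short hierarchically hyperbolic groups II: quotients and the Hopf property for Artin groups}, preprint, 2024.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem{NP} S. Nishikawa and N. Petrosyan, \emph{Dehn fillings, equivariant homology, and the Baum--Connes conjecture}, arXiv:2509.15070.

\bibitem{OAI} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026, github.com/openai/math.

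\bibitem{OT} P. Orlik and H. Terao, \emph{Arrangements of hyperplanes}, Springer, 1992.

\bibitem{OO1} H. Oyono-Oyono, \emph{Baum--Connes conjecture and group actions on trees}, K-Theory 24 (2001).

\bibitem{OO2} H. Oyono-Oyono, \emph{Baum--Connes conjecture and extensions}, J. Reine Angew. Math. 532 (2001).

\bibitem{Par} L. Paris, \emph{Artin monoids inject in their groups}, Comment. Math. Helv. 77 (2002).

\bibitem{Pim} M. Pimsner, \emph{KK-groups of crossed products by groups acting on trees}, Invent. Math. 86 (1986).

\bibitem{Sch} T. Schick, \emph{Finite group extensions and the Baum--Connes conjecture}, Geom. Topol. 11 (2007).

\bibitem{Squ} C.~C. Squier, \emph{On certain 3-generator Artin groups}, Trans. Amer. Math. Soc. 302 (1987).

\bibitem{Tu} J.-L. Tu, \emph{The Baum--Connes conjecture and discrete group actions on trees}, K-Theory 17 (1999).

\end{thebibliography}

\end{document}
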